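\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\opL}{\mathfrak{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sloc}{\mathrm{sloc}}
\DeclareMathOperator{\Mp}{Mp}

\begin{document}

\title[Generic sharpness of the homogeneous dimension]{Abnormal curves and the generic sharpness of the homogeneous dimension in the multiplier theorem for sub-Laplacians}
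\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sharp Mihlin--H\"ormander index on $L^p$ is determined for generic step-two sub-Laplacians of odd rank and large corank on an arbitrary compact manifold. It is $Q|1/p-1/2|$, where $Q$ is the homogeneous dimension. For large odd rank and any positive corank, the same holds generically in an open set of structures. In particular, the index of a compact manifold can exceed the indices of all its tangent groups. The proof uses Gaussian beams that branch along chaotic abnormal curves.
\end{abstract}

\maketitle

\section{Introduction}

The Mihlin--H\"ormander theorem requires $d/2$ derivatives of a multiplier on $\R^d$, and Seeger and Sogge \cite{SS} showed that this number is also the right one for elliptic operators on compact $d$-manifolds. For sub-Laplacians, heat kernel methods give the larger number $Q/2$, where $Q$ is the homogeneous dimension. Much work has gone into lowering it. Ahrens, Cowling, Martini and M\"uller \cite{ACMM} reach $d/2$ on quaternionic spheres, and they point to the open problem of finding sharp results for sub-Laplacians as general as those of \cite{SS}. We solve this problem for generic step-two structures of odd rank and large corank. For these, $Q/2$ cannot be lowered at all.

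Let $M$ be a closed connected $d$-manifold with a smooth positive measure. A \emph{structure of rank $r$} is a rank-$r$ subbundle $H\subseteq TM$ with a smooth fibre metric. With the $C^\infty$ topology, these structures form a Baire space $\cS_r(M)$. The sub-Laplacian $\opL$ of a structure is defined by $\langle \opL f,f\rangle=\int_M|\nabla_Hf|^2$, and is essentially self-adjoint on $C^\infty(M)$ \cite{Che}. We set
\[
k=d-r,\qquad Q=r+2k .
\]
The structure has \emph{step two} if $H+[H,H]=TM$, and then $Q$ is its homogeneous dimension. Step two is an open condition. By Thom's transversality theorem it is also dense when $4k\le r(r-3)$.

Let $\|F\|_{L^\infty_{s,\sloc}}=\sup_{t\ge0}\|F(t\cdot)\psi\|_{L^\infty_s(\R)}$, where $L^\infty_s$ is the $L^\infty$ Sobolev space of order $s$ and $\psi\in C_c^\infty((0,\infty))$ equals $1$ on $[1/2,3]$. For $1<p<\infty$, let $\varsigma_p(\opL)$ be the infimum of the $s>0$ for which
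\begin{equation}\label{eq:MH}
\|F(\opL)\|_{L^p\to L^p}\le C\,\|F\|_{L^\infty_{s,\sloc}}
\end{equation}
for all continuous $F$, and let $\varsigma(\opL)=\sup_p\varsigma_p(\opL)$. In step two, balls of radius $\varrho$ have measure comparable to $\min\{1,\varrho^Q\}$ and the heat kernel has Gaussian bounds \cite{JS}. Hence $F(\opL)$ is of weak type $(1,1)$ when $\|F\|_{L^\infty_{s,\sloc}}<\infty$ for some $s>Q/2$ \cite[Theorem 3.1]{DOS}, and interpolation with $L^2$ gives
\begin{equation}\label{eq:upper}
\varsigma_p(\opL)\le Q\,|1/p-1/2| .
\end{equation}

\begin{thm}\label{thm:generic}
There is an absolute constant $C_0$ with the following property. Suppose that $r\ge9$ is odd and $d\ge C_0r$. Then all structures in a residual subset of $\cS_r(M)$ satisfy
\begin{equation}\label{eq:main}
\varsigma_p(\opL)\ge Q\,|1/p-1/2|\qquad\text{for all }p\in(1,\infty).
\end{equation}
For those of step two, equality holds for all $p$, and $Q/2$ is the critical index for weak type $(1,1)$.
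\end{thm}

The same phenomenon occurs in every positive corank.

\begin{thm}\label{thm:open}
There is an absolute constant $r_0$ with the following property. Suppose that $r\ge r_0$ is odd and $k\ge1$. Then there is an open subset of $\cS_r(M)$, dense in the $C^0$ topology, on a residual subset of which the conclusions of Theorem \ref{thm:generic} hold.
\end{thm}

The lower bounds hold a fortiori for the $L^2$ Sobolev norms used in \cite{ACMM}. The proof also gives a necessary condition for Bochner--Riesz summability.

\begin{cor}\label{cor:BR}
The residual sets above may be chosen so that, for all $p\in[1,\infty]$ and $0\le\kappa<Q|1/p-1/2|-1/2$, the means $(1-t\opL)_+^\kappa$ are not bounded on $L^p(M)$ uniformly in $t>0$.
\end{cor}

Let us compare these statements with earlier work. On stratified groups the bound $Q/2$ is due to Christ \cite{Chr} and to Mauceri and Meda \cite{MaMe}. The index is in fact $d/2$ on Heisenberg groups \cite{He,MS}, on step-two groups with $k\le2$ or $d\le7$ \cite{MM14}, on the Engel group \cite{HY}, and on complex and quaternionic spheres \cite{CKS,ACMM}. Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that $\varsigma_p\ge d|1/p-1/2|$ for all bracket-generating structures, and asked whether equality always holds. Yang \cite{Y} has recently answered in the negative, with step-two groups for which $\varsigma>d/2$. However, $\varsigma<Q/2$ on every step-two group, by a theorem of Martini and M\"uller \cite{MM16}.

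Theorem \ref{thm:generic} shows that this strict inequality fails generically on compact manifolds. So the index of a compact equiregular manifold is not the largest index of its tangent groups. When $k\le2$, Theorem \ref{thm:open} gives manifolds with index $Q/2$ all of whose tangent groups have index $d/2$. For example, add one vertical direction to the horizontal distribution of a quaternionic sphere of large dimension $d$. Uniformly close to the resulting structure there are step-two structures with index $(d+2)/2$. We make no claim about even rank, and we have not computed $C_0$ and $r_0$.

In Section \ref{s:versal} we single out certain covectors in the annihilator $H^\perp\subset T^*M$, which we call \emph{versal}. Having a versal covector is an open condition, with the density properties that the theorems require. By a category argument, our results then reduce to the following estimate.

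\begin{prp}\label{prp:key}
Suppose that a structure has a versal covector. Let $K\in\mathbb N$, $2<p<\infty$ and $s<Q(1/2-1/p)$. For all large $\lambda$ there are a structure with sub-Laplacian $\opL_\lambda$ and functions $F_\lambda,F^\flat_\lambda\in C_c^\infty((0,\infty))$ such that these structures tend to the given one in $C^K$ as $\lambda\to\infty$, and, for all $\kappa\ge0$,
\begin{align*}
\|F_\lambda(\opL_\lambda)\|_{L^p\to L^p}&\ge\lambda^{s},&
\|F_\lambda\|_{L^\infty_{\kappa,\sloc}}&\le\lambda^{\kappa+o(1)},\\
\|F^\flat_\lambda(\opL_\lambda)\|_{L^p\to L^p}&\ge\lambda^{s-1/2},&
\|F^\flat_\lambda\|_{(\kappa)}&\le\lambda^{\kappa+o(1)}.
\end{align*}
Here $\|F\|_{(\kappa)}=\int_0^\infty|F^{(\kappa+1)}(\sigma)|\,\sigma^\kappa\,d\sigma$, with the Weyl fractional derivative.
\end{prp}

The proof is completed in Section \ref{s:final}, and the idea is as follows. In step two, a wave of frequency $\lambda$ issuing from a point has $L^2$ norm about $\lambda^{Q/2}$, and is carried mostly by covectors near $H^\perp$. An improvement of \eqref{eq:upper} requires this part of the wave to stay in a set of small measure. When $r$ is odd, it travels along abnormal curves. Near a versal covector, these curves imitate an Anosov flow at small scales (Section \ref{s:versal}). A beam along such a curve is stretched, and it can be split repeatedly into new beams (Section \ref{s:beams}). After a small random perturbation of $H$ (Section \ref{s:random}), the beams hardly overlap until they fill a set of measure $\lambda^{-\gamma}$, with $\gamma>0$ arbitrarily small (Section \ref{s:tree}).

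Several ingredients have precedents. Propagation along abnormal curves was studied by Melrose \cite{Me}, Savale \cite{Sa}, and Colin de Verdi\`ere and Letrouit \cite{CL}. Hakavuori \cite{Ha} showed that trajectories of polynomial vector fields lift to abnormal curves in Carnot groups, and Section \ref{s:versal} is a stable version of this idea for one particular flow. Gaussian beams are classical \cite{Ra}. The decay of amplitudes along our branches is an analogue of Anantharaman's hyperbolic dispersion estimate \cite{An}. Random perturbations were used to spread waves on negatively curved Riemannian manifolds by Eswarathasan and Rivi\`ere \cite{ER} and by Ingremeau and Vogel \cite{IV}. Lemma \ref{lem:visible} is in the spirit of Coron's return method \cite{Co}.

\subsection*{Notation}
We put $n=d-1$. Positive constants $C,c$ may depend on the given structure and on $K$. When they occur in exponents, they do not depend on the small parameters $\gamma,\delta$ introduced later. We write $a\lessapprox b$ if $a\le\lambda^{o(1)}b$. A function is \emph{tame} if it and each of its derivatives are $\lessapprox1$. We use the scales
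\[
\eta_j=\exp\bigl(-(\log\lambda)^{j/6}\bigr)\quad(j=1,\dots,5),\qquad \eta=\eta_1,
\]
with $\eta_4$ rounded so that $1/\eta_4$ is an integer. Each of them is $\lambda^{-o(1)}$, and is eventually smaller than any power of the preceding one and of $1/\log\lambda$.

\section{Versal covectors}\label{s:versal}

Let $\Omega$ be the symplectic form of $T^*M$. A \emph{characteristic} is a curve in $H^\perp\setminus0$ tangent to the kernel of $\Omega|_{H^\perp}$; its projection to $M$ is an abnormal curve. For a local frame $X_1,\dots,X_r$ of $H$, let $h_i(\rho)=\langle\rho,X_i\rangle$, with Hamiltonian field $\vec h_i=\{h_i,\cdot\}$. Signs are such that $\vec h_i$ projects to $X_i$. The kernel consists of the combinations $\sum u_i\vec h_i$ that are tangent to $H^\perp$.

We first fix the flow that the characteristics will imitate.

\begin{lem}\label{lem:model}
There are a bounded open set $O\subset\R^7$, polynomials $f_1,\dots,f_4$ and a $1$-form $\alpha=\sum\alpha_a\,dx_a$ with linear coefficients such that $df_1\wedge\dots\wedge df_4\wedge\alpha\wedge d\alpha\ne0$ on $\overline O$, the manifold $N=O\cap\{f_1=\dots=f_4=0\}$ is compact and nonempty, and the Reeb flow of $\alpha|_N$ is Anosov.
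\end{lem}

\begin{proof}
Give a closed surface $\Sigma\subset\R^3$ of genus two a hyperbolic metric. The Euclidean inner product embeds $T^*\Sigma$ in $\R^3\times\R^3\times\{0\}$, and $\alpha=\sum_{a\le3}x_{a+3}\,dx_a$ restricts to the Liouville form. The hyperbolic unit cotangent bundle is cut out by four smooth functions with independent differentials, and its Reeb flow is the geodesic flow. Approximate these functions by polynomials in $C^3$. The Anosov property persists, since it is $C^1$-open \cite{KH}.
\end{proof}

Let $R$ be the vector field on $O$ which is the Reeb field of $\alpha$ on each level set of $(f_1,\dots,f_4)$. Let $\mathfrak f$ be the free Lie algebra on the letters $1,\dots,7$. Fix a homogeneous basis, and write $|w|$ for the length of a homogeneous element. Set
\[
A=f_1\,df_2+f_3\,df_4+\eta\,\alpha .
\]
The homomorphism that sends the letter $a$ to $\partial_a+A_a\partial_z$ sends each $w$ with $|w|\ge2$ to $B_w\partial_z$, for a polynomial $B_w$ on $\R^7$. We have $B_{[a,b]}=dA(\partial_a,\partial_b)$ and $B_{[a,w]}=\partial_aB_w$. Fix an absolute constant $D\ge5$ such that $B_w=0$ for $|w|\ge D-2$ and all $\eta$.

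Let $r\ge9$ be odd. Suppose that $(\{h_i,h_j\})_{i,j\ge8}$ is invertible at $\rho_0\in H^\perp$. Then $\cM=\{h_8=\dots=h_r=0\}$ is a conic symplectic manifold near $\rho_0$. Taking Poisson brackets of $h_1,\dots,h_7$ \emph{on $\cM$}, we obtain functions $h_w$ for $w\in\mathfrak f$, homogeneous of degree one. Let $V_w$ be their Hamiltonian fields on $\cM$. We call $\rho_0$ \emph{versal} if, for some frame with this invertibility property,
\begin{enumerate}[label=(V\arabic*)]
\item the functions $h_w$, for basis elements with $|w|\le D$, vanish at $\rho_0$ and have independent differentials there;
\item the projections to $TM$ of the vectors $V_w(\rho_0)$, for basis elements with $|w|\le2$, are independent.
\end{enumerate}

\begin{prp}\label{prp:versal}
The structures with a versal covector form an open subset of $\cS_r(M)$. It is dense if $d\ge C_0r$, and $C^0$-dense if $r\ge r_0$ and $k\ge1$.
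\end{prp}

\begin{proof}
Openness follows from the implicit function theorem.

In the free Lie algebra on $r$ letters, call the letters $8,\dots,r$ high. Let $\mathfrak w$ be the span of the monomials of length at most $D$ with at most one occurrence of a high letter. Then $\dim\mathfrak w<C_0r$ for an absolute constant $C_0$. Write $X_w$ for the iterated brackets of the frame. Consider the following condition at a point $o$:
\begin{enumerate}
\item[($*$)] the map $w\mapsto X_w(o)$ is injective on $\mathfrak w$, and its range is annihilated by a covector $\rho_0$ for which $(\langle\rho_0,[X_i,X_j]\rangle)_{i,j\ge8}$ is invertible.
\end{enumerate}

We claim that such a $\rho_0$ is versal. Let $I_m$ be the ideal of functions on $\cM$ generated by the $\langle\rho,X_w\rangle$, where $|w|\le m$ and $w$ has exactly one high letter. We have $V_a=\vec h_a+\sum_{i\ge8}c_{ai}\vec h_i$ with $c_{ai}\in I_2$, so $V_aI_m\subseteq I_{m+1}$. For $w\in\mathfrak f$,
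\[
V_a\langle\rho,X_w\rangle=\langle\rho,X_{[a,w]}\rangle+\sum_{i\ge8}c_{ai}\langle\rho,X_{[i,w]}\rangle .
\]
By induction, $h_w-\langle\rho,X_w\rangle\in I_{|w|}^2$. So for $|w|\le D$ these two functions have the same $1$-jet at $\rho_0$. Restricting to the fibre over $o$ gives (V1). Moreover $V_w(\rho_0)$ projects to $X_w(o)$ modulo $X_8,\dots,X_r$, which gives (V2).

If $d\ge C_0r$, some frame on $\R^d$ satisfies ($*$). Indeed, take the quotient of the free Lie algebra by the monomials of length greater than $D$, those of length at least $3$ with two or more high letters, and the kernel of a symplectic form regarded as a functional on the brackets of two high letters. The quotient is $\mathfrak w\oplus\R$ as a vector space. The left-invariant generators on the corresponding group, times a Euclidean factor, satisfy ($*$).

Join any given frame to this one by a line segment, in local coordinates. Let $\rho_\theta$ be the covector obtained as the exterior product of the vectors $X_w(o)$ at parameter $\theta\in[0,1]$, for $w$ in a basis of $\mathfrak w$, and of a fixed basis of the Euclidean factor. Then $\det(\langle\rho_\theta,[X_i,X_j]\rangle)_{i,j\ge8}$ is a polynomial in $\theta$ that does not vanish at $\theta=1$. Hence ($*$) holds for all small $\theta\ne0$. Cutting off the perturbation proves density.

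Finally, let $r=7+2m$, where $7+m$ is at least the dimension of the free nilpotent group of step $D$ on seven generators. Realize its left-invariant generators $X_1,\dots,X_7$ on $\R^7_x\times\R^m_y$, adding idle variables if necessary. Introduce further variables $v\in\R^m$ and $z\in\R^k$, and take $\partial_{v_j}$ and $\partial_{y_j}-v_j\partial_{z_1}$ as the remaining fields. Near $\rho_0=dz_1$ at the origin, forgetting $v$ identifies $\cM$ symplectically with an open subset of $T^*\R^{7+m+k}$. So $h_w=\langle\rho,X_w\rangle$, and $\rho_0$ is versal. Any distribution can be changed into this model near a point by a $C^0$-small modification: match the two planes at the point by a linear change of coordinates, and interpolate in a small ball.
\end{proof}

From now on we fix a structure with a versal covector $\rho_0$.

\begin{prp}\label{prp:normal}
There are local coordinates $q_0,\dots,q_n$ on $M$ with the following property. Set
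\[
\ell=\eta^D,\qquad t=q_0/\ell^2,\qquad x=(q_1,\dots,q_n)/\ell,\qquad x'=(x_1,\dots,x_7).
\]
A conic open subset of $H^\perp$, on which $x$ is bounded, has coordinates $(t,x',\zeta'',\nu)$ ranging over $|t|<1/\eta$, $x'\in O$, $|\zeta''|<1$, $\nu>0$. Here $\zeta''$ is homogeneous of degree zero and $\nu$ is linear on the fibres. On this set the kernel of $\Omega|_{H^\perp}$ is a line on which $dt\neq0$. With $\zeta=(x',\zeta'')$, the characteristics satisfy
\begin{equation}\label{eq:normal}
\frac{d\zeta}{dt}=(R(x'),0)+O(\eta),\qquad \frac{d\log\nu}{dt}=O(\eta).
\end{equation}
The error bounds also hold for all derivatives in $(t,\zeta)$.
\end{prp}

\begin{proof}
By (V2), there are coordinates centred at the base point such that, at $\rho_0$,
\[
V_aq_b=\delta_{ab},\qquad V_aq_0=0,\qquad V_{[a,b]}q_0=d\alpha(\partial_a,\partial_b)\qquad(1\le a,b\le7).
\]
Then $V_bV_aq_0(\rho_0)-\partial_b\alpha_a$ is symmetric in $a,b$. We make it vanish by subtracting from $q_0$ a quadratic form in $q_1,\dots,q_7$.

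Choose $\nu$ linear on the fibres, with $\nu(\rho_0)=1$. By (V1), the differentials $dh_w$ with $|w|\le D-2$ annihilate the vectors $V_{w'}(\rho_0)$ with $|w'|\le2$. On the span of these vectors $dq_0,\dots,dq_7$ are independent. So $q_0,\dots,q_7$ and the $h_w/\nu$ with $|w|\le D-2$ can be completed, by functions $g_j$, to coordinates on $\cM/\R_+$ centred at $\rho_0$. We may arrange that $V_ag_j(\rho_0)=0$, so that $V_a=\partial/\partial q_a$ at $\rho_0$.

On $H^\perp=\{h_1=\dots=h_7=0\}\subset\cM$, define $\zeta''=(\zeta_w,\zeta_j)$ by
\[
h_w/\nu=\ell^{D-|w|}\bigl(B_w(x')+\eta^{|w|}\zeta_w\bigr)\quad(2\le|w|\le D-2),\qquad g_j=\ell^2\eta^{-1}\zeta_j .
\]
In the stated range, $q_1,\dots,q_7$ are $O(\ell)$ and the other coordinates on $\cM/\R_+$ are $O(\ell^2/\eta)$. Hence a smooth function on $\cM/\R_+$ that vanishes at $\rho_0$ is $O(\ell)$. If its $V_a$-derivatives vanish there too, it is $O(\ell^2/\eta)$. Both bounds persist under differentiation in $(t,\zeta)$.

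The kernel consists of the vectors $\ell\sum u_aV_a$, where $u$ lies in the kernel of the matrix $(h_{[a,b]})=\nu\ell^{D-2}(dA+O(\eta^2))$. The exterior cube of $dA+O(\eta^2)$ is
\[
6\eta\,df_1\wedge\dots\wedge df_4\wedge d\alpha+O(\eta^2).
\]
So this kernel is spanned by a vector $u=R(x')+O(\eta)$. Let a dot denote the derivative along $\ell\sum u_aV_a$. By the preceding paragraph,
\[
\dot x'=u+O(\ell),\qquad \dot t=\alpha(u)+O(\ell/\eta)=1+O(\eta),\qquad \dot\zeta_j=O(\eta),\qquad\dot\nu=O(\ell)\nu .
\]
If $|w|<D-2$, the derivative of $h_w/\nu$ is $\ell^{D-|w|}(u\cdot\nabla B_w+O(\eta^{|w|+1}))$, whence $\dot\zeta_w=O(\eta)$. If $|w|=D-2$, then $B_w=0$, and $h_{[a,w]}/\nu=O(\ell^2/\eta)$ by (V1). Thus $\dot\zeta_w=O(\ell\eta^{1-D})=O(\eta)$ in this case too.
\end{proof}

Let $\cP_t$ be the slice of this set at a given $t$, and write covectors as $\xi_0\,dt+\xi\cdot dx$. Forgetting $\xi_0$ identifies $\cP_t$ with an open subset of the annihilator of $H_t=H\cap\ker dt$ in $T^*\R^n$. It is a symplectic submanifold of dimension $n+k$. The characteristic flow between slices is symplectic and homogeneous, so it preserves $\xi\cdot dx$.

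We shall always have $\nu\simeq1$. All the rescalings above are by powers of $\eta$. Consequently the passage between $(\zeta,\nu)$ and $(x,\xi)$, the symplectic form of $\cP_t$, and their inverses have derivatives of each order bounded by powers of $1/\eta$. Likewise $\eta^C\le|\xi|\le\eta^{-C}$, and $\zeta\mapsto x$ is a submersion with singular values at least $\eta^C$.

\section{Random perturbations}\label{s:random}

Let $(Y_l)_{0\le l<l_*}$ be a basis of the polynomial vector fields of degree at most $3$ on $\R^n$, cut off outside a large ball. Let $\chi\in C_c^\infty((0,1))$ be nonnegative, with integral $1$. Define $Y(t)=\sum_lc_l(t)Y_l$, where
\begin{equation}\label{eq:profile}
c_l(t)=\eta_2^{K+1}\sum_i\chi(t/\eta_2-il_*-l)+\eta_5\sum_i\omega_{l,i}\,\chi(t/\eta_4-i).
\end{equation}
The sums run over the integers $i$ for which the bump is supported in $[0,(\log\lambda)^2]$. The parameters $\omega_{l,i}$ are independent and uniformly distributed in $[-1,1]$.

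We push the structure forward by the automorphism $1+Y(t)\otimes dt$ of $TM$. In the original coordinates the change is $O(\eta^{-C}\eta_2)=o(1)$ in $C^K$, and the new coefficients are tame. On $H^\perp$ the effect is to replace $\xi_0$ by $\xi_0-\xi\cdot Y(t)$. So $H_t$ and $\cP_t$ are unchanged, and we keep the coordinates $(\zeta,\nu)$ on $\cP_t$. The characteristic vector field acquires the additional term $\Xi_{Y(t)}$, where $\Xi_Y$ denotes the Hamiltonian field of $\xi\cdot Y(x)$ on $\cP_t$. In particular \eqref{eq:normal} still holds, together with its $\zeta$-derivatives.

From now on, characteristics are those of the perturbed structure, and distances between them are measured in the variable $\zeta$. All the curves that we use start at $t=0$ within $\eta$ of $N\times\{0\}$. They follow characteristics for a time $O(\log\lambda)$, with boundedly many jumps of size at most $\lambda^{-1/2}$. Since $Rf_j=0$, they stay within $\eta^{1/2}$ of $N\times\{0\}$. We consider only such positions and times.

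The aim of this section is to prove the following estimates for pairs of characteristics.

\begin{prp}\label{prp:pairs}
Fix two points at distance $\varrho>0$ at an integer time $i\ge0$, and follow the characteristics through them to a time $t\in[i+1,i+2]$. Freeze all the parameters $\omega$ except those of the bumps in $[i,i+1]$.
\begin{enumerate}[label=(\roman*)]
\item If $\varrho\ge\eta_3$, then the law of $(\zeta(t),\tilde\zeta(t))$ has density $\lessapprox1$.
\item If $\varrho\le\eta_3$, then $\mathbb P(|x(t)-\tilde x(t)|\le\varrho')\lessapprox(\varrho'/\varrho)^{n-1}$ for all $\varrho'>0$.
\end{enumerate}
\end{prp}

The perturbations are vector fields on $M$, so they cannot act independently on two covectors over the same point. The first sum in \eqref{eq:profile} removes this difficulty.

\begin{lem}\label{lem:visible}
In the situation above, for every $\omega$ there is $t_0\in[i+\frac13,i+\frac23]$ such that $|x(t_0)-\tilde x(t_0)|\ge\eta_2^C\varrho$.
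\end{lem}

\begin{proof}
The distance is comparable to $\varrho$ throughout $[i,i+2]$. Let $\Xi^x_l$ be the $x$-component of $\Xi_{Y_l}$. We claim that, at each time,
\begin{equation}\label{eq:separate}
|x-\tilde x|+\max_l|\Xi^x_l(\zeta)-\Xi^x_l(\tilde\zeta)|\ge\eta^C\varrho .
\end{equation}
By Lipschitz continuity it suffices to treat the case $x=\tilde x$. Normalize both covectors by $\nu=1$. There is a unit vector $v$ with $\xi\cdot v=0$ and $|\tilde\xi\cdot v|\ge\eta^C\varrho$. Take $Y=\phi v$, where $\phi$ is affine, vanishes at $x$, and has a unit gradient lying in $H_t$ at $x$. The differential of the Hamiltonian $\xi\cdot Y$ is zero at the first covector and is $(\tilde\xi\cdot v)\,d\phi$ at the second. The $x$-component of the Hamiltonian field of $\phi$ on $\cP_t$ is the vector of $H_t$ dual to $d\phi|_{H_t}$ under the form $(X,X')\mapsto\tilde\xi\cdot[X,X']$. It has length at least $\eta^C$, and \eqref{eq:separate} follows.

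Apply \eqref{eq:separate} at time $i+\frac12$. If its first term is the larger one, we are done. Otherwise choose $l$ realizing the maximum. Within $O(\eta_2)$ of $i+\frac12$ there is a time at which $|c_l^{(K+2)}|\simeq1/\eta_2$, while all other derivatives of order at most $K+2$ of the functions \eqref{eq:profile} are bounded. At that time, $x^{(K+3)}$ equals $c_l^{(K+2)}\Xi_l^x(\zeta)$ plus a function of $\zeta$ with Lipschitz constant at most $\eta^{-C}$. Hence $|(x-\tilde x)^{(K+3)}|\ge\varrho$ there. On the other hand $|(x-\tilde x)^{(K+4)}|\le\eta_2^{-C}\varrho$ throughout. A finite difference of order $K+3$ with step $\eta_2^{C+1}$ now gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:pairs}]
We use an elementary fact. Suppose that a map on a fixed cube has $C^2$ norm $\lessapprox1$, and that its differential has everywhere at least $m$ singular values $\gtrapprox1$. Then the preimage of a ball of radius $\varrho'$ has measure $\lessapprox(\varrho')^m$. To see this, divide the cube into $\lambda^{o(1)}$ smaller cubes, on each of which one $m\times m$ minor is nearly constant and has inverse $\lessapprox1$, and apply Fubini's theorem.

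Choose $t_0$ by Lemma \ref{lem:visible}, with the parameters in $[i,i+1]$ set to zero. By Gronwall's inequality, the conclusion of the lemma then holds at $t_0$ for all values of these parameters. Freeze all parameters except those of an interval $[i'\eta_4,(i'+1)\eta_4]$ containing $t_0$, and identify the remaining ones with a cubic vector field $Y$. The derivative of $\zeta(t)$ in the direction $Y$ is
\begin{equation}\label{eq:variation}
\eta_4\eta_5\bigl(d\Phi_{t,t_0}\,\Xi_Y(\zeta(t_0))+O(\eta^{-C}\eta_4|Y|)\bigr),
\end{equation}
where $\Phi$ is the flow and we drop the $\nu$-component. The error term is Lipschitz in the initial point, with the same bound.

(i) By Hermite interpolation, the $1$-jets of $Y$ at $x(t_0)$ and $\tilde x(t_0)$ can be prescribed at the cost of a factor $\eta_3^{-C}$. So can the differentials of $\xi\cdot Y$ at the two covectors. By \eqref{eq:variation}, $(\zeta(t),\tilde\zeta(t))$ is a submersion in $Y$, with singular values $\gtrapprox1$.

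(ii) Let $(x,\xi)$ and $(\tilde x,\tilde\xi)$ be the covectors at time $t_0$, normalized by $\nu=1$, and let $\sigma=|x-\tilde x|$. Take $Y=\phi v+\phi\phi'v_0$. Here $\phi,\phi'$ are affine and vanish at $x$, $|d\phi|=1$, $\phi(\tilde x)=\sigma$, $\xi\cdot v=0$ and $v_0=\xi/|\xi|^2$. The differential of the Hamiltonian vanishes at the first covector. At the second it is
\[
\sigma\,v\cdot d\xi+(\tilde\xi\cdot v)\,d\phi+\sigma\,d\phi'+\phi'(\tilde x)\,d\phi+O(\eta^{-C}\varrho^2|d\phi'|).
\]
This expression is triangular in $(v,d\phi')$, and $\sigma\ge\eta_2^C\varrho$. So it equals $\varrho(a\cdot d\xi+b\cdot dx)+O(\eta_2^{-C}\varrho^2)$ for any prescribed unit vector $(a,b)$ in the hyperplane $a\cdot\xi=0$, with $Y$ linear in $(a,b)$ and $|Y|\le\eta_2^{-C}$.

Taking the Hamiltonian vector of a covector, transporting it to time $t$ and projecting to $\R^n$ defines a surjection with singular values at least $\eta^C$. Restriction to a hyperplane loses at most one of them. Since $\varrho\le\eta_3$, the errors above and in \eqref{eq:variation} are harmless. Thus the differential of $Y\mapsto(\tilde x(t)-x(t))/\varrho$ has $n-1$ singular values $\gtrapprox1$. This map has $C^2$ norm $\lessapprox1$, and (ii) follows.
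\end{proof}

\section{A tree of characteristics}\label{s:tree}

Fix a small $\gamma>0$, and then $\delta>0$ much smaller than $\gamma$. Let $t_j=j\lceil\delta\log\lambda\rceil$. We begin with the linearized flow.

Write a vector at $\zeta$ as $\Delta=\Delta^u+\Delta^s+\Delta^c$. Here $\Delta^u$ and $\Delta^s$ lie in the unstable and stable lines of $R|_N$ at the nearest point of $N\times\{0\}$, and $\Delta^c$ lies in the span of $R$ and the normal space of $N\times\{0\}$ at that point.

\begin{lem}\label{lem:hyp}
Consider one of our curves at the integer times $i\in[a,b]$, and let $A_i$ be the differential at $\zeta(i)$ of the flow from time $i$ to time $i+1$. If $|\Delta_{i+1}-A_i\Delta_i|\le\eta|\Delta_i|+\beta$ for $a\le i<b$, then
\begin{equation}\label{eq:hyp}
\max_i|\Delta_i|\lessapprox|\Delta_a^s|+|\Delta_b^u|+\min\{|\Delta_a^c|,|\Delta_b^c|\}+\beta .
\end{equation}
\end{lem}

\begin{proof}
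Let $\Delta^0$ be the component along $R$. Measure the normal component by $\Delta^\perp=(df_1,\dots,df_4,d\zeta'')(\Delta)$, which is preserved by the flow of $(R,0)$. The Anosov splitting is H\"older continuous \cite{KH}. So, by \eqref{eq:normal},
\[
\Delta^\perp_{i+1}=\Delta_i^\perp+O(\eta^c|\Delta_i|+\beta).
\]
In an adapted metric we also have, up to errors $O(|\Delta^\perp_i|+\eta^c|\Delta_i|+\beta)$,
\begin{equation}\label{eq:rates}
\Delta^0_{i+1}=\Delta^0_i,\qquad|\Delta^s_{i+1}|\le e^{-c}|\Delta^s_i|,\qquad|\Delta^u_i|\le e^{-c}|\Delta^u_{i+1}| .
\end{equation}
Sum these relations over $O(\log\lambda)$ steps, and absorb the term $(\log\lambda)^2\eta^c\max|\Delta_i|$.
\end{proof}

Consider a characteristic starting at time $t_j$. Let $S(t)$ be the linearized flow from $T\cP_{t_j}$ to $T\cP_t$ along it. Let $\bv$ be a unit vector in the unstable line at time $t_j$, with $d\nu(\bv)=0$. Let $J$ be the length of the $\zeta$-component of $S(t_{j+1})\bv$, and set $\be(t)=J^{-1}S(t)\bv$. Denote by $\Gamma_J$ the symplectic map that multiplies the first position coordinate by $J$ and the dual momentum by $1/J$.

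\begin{lem}\label{lem:linear}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item $\lambda^{c\delta}\le J\le\lambda^{C\delta}$.
\item On time intervals of length $O(\log\lambda)$, the inhomogeneous linearized equation has a linear solution operator of norm $\lessapprox1$ on bounded functions.
\item $S(t_{j+1})=S_1\Gamma_JS_2$, where $S_1:\R^{n+k}\to T\cP_{t_{j+1}}$ and $S_2:T\cP_{t_j}\to\R^{n+k}$ are symplectic maps of norm $\lessapprox1$, and $S_1$ sends the first basis vector to $\be(t_{j+1})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The upper bound is Gronwall's inequality. By \eqref{eq:rates}, for small $c'$ the cone $|\Delta^s|+|\Delta^0|\le|\Delta^u|$, $|\Delta^\perp|\le c'|\Delta^u|$ is invariant, and $\Delta^u$ grows exponentially in it.

(ii) By \eqref{eq:hyp}, the system $\Delta_{i+1}=A_i\Delta_i+\beta_i$ with prescribed $\Delta^s_a,\Delta^c_a,\Delta^u_b$ has at most one solution. It is a square linear system, so it has exactly one, and \eqref{eq:hyp} bounds it. The values at intermediate times and the $\nu$-component are found by integration.

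(iii) Given $\bw$, let $\bw'$ be the initial value of the homogeneous solution which has no unstable component at time $t_{j+1}$, and whose other components at time $t_j$ are those of $\bw$. Then $\bw-\bw'$ is a multiple of $\bv$, and $|\bw'|+|S(t_{j+1})\bw'|\lessapprox|\bw|$. Hence $S(t_{j+1})\bw$ is the sum of a multiple of $\be(t_{j+1})$ of size $\lessapprox J|\bw|$ and a vector of size $\lessapprox|\bw|$. Moreover
\[
\Omega(\be(t_{j+1}),S(t_{j+1})\bw)=J^{-1}\Omega(\bv,\bw).
\]
Since $|\be(t_{j+1})|=\lambda^{o(1)}$, we may choose $S_1$ as stated. These estimates then say that $\Gamma_J^{-1}S_1^{-1}S(t_{j+1})$ has norm $\lessapprox1$.
\end{proof}

Fix an integer $j_*\ge r/(c\delta)$, with $c$ as in (i), and let $\varepsilon=\delta/j_*$. We construct a forest whose nodes are characteristics, with levels $0,\dots,j_*$.

Fix a covector with $t=0$, $\zeta\in N\times\{0\}$ and $\nu=1$, and let $o$ be its base point. In the affine space $H_o^\perp\cap\{\nu=1\}$, take the points of a lattice of mesh $1/\lambda$ that lie within $\eta_2$ of this covector. The characteristics through them are the \emph{roots}. There are $\lambda^{k-1+o(1)}$ roots, and each has weight $1$.

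Let $P$ be a node of level $j$ and weight $\pi_P$, and define $J=J_P$ and $\bv$ as above. The \emph{children} of $P$ are the characteristics $P_i$ that pass at time $t_j$ through
\[
\zeta_P(t_j)+i(\lambda J)^{-1}\bv,\qquad i\in\Z,\quad|i|\le J\lambda^\varepsilon,
\]
with the same $\nu$ as $P$. Each has weight $\pi_P/J$. A child stays within $\lambda^{C\delta-1}$ of its parent up to time $t_{j+1}+2$. By Taylor's formula,
\begin{equation}\label{eq:children}
P_i(t)=P(t)+i\lambda^{-1}\be(t)+O(\lambda^{C\delta-2})\qquad(t_{j+1}\le t\le t_{j+1}+2)
\end{equation}
in either system of coordinates, and the same holds for the $t$-derivatives. The weights of the nodes of level $j$, and their positions at time $t_j$, depend only on the bumps before $t_j$. The total weight of each level is $\lessapprox\lambda^{k-1+\delta}$.

A \emph{leaf} is the first node in its line of descent with weight at most $\lambda^{\gamma-r}$. Every line of descent contains a leaf. Leaves have weight at least $\lambda^{\gamma-r-C\delta}$, so there are at most $\lambda^{n-\gamma+C\delta}$ of them. To a leaf $P$ of level $j$ we associate the tube
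\[
\{(t,x):t_j+1\le t\le t_j+2,\ |x-x_P(t)|\le\lambda^{\delta-1}\}.
\]
Let $\fm(t,x)$ be the number of tubes containing $(t,x)$. Then $\int\fm\le\lambda^{C\delta-\gamma}$. The next result says that points of high multiplicity contribute much less.

\begin{prp}\label{prp:overlap}
There is a choice of $\omega$ for which
\[
\int_{\fm>\lambda^{(k+1)\gamma}}\fm^2\,dt\,dx\le\lambda^{C\delta-2\gamma}.
\]
\end{prp}

\begin{proof}
Fix a level $j$ and a time $t\in[t_j+1,t_j+2]$. Two nodes of level $j$ \emph{meet} if $|x(t)-\tilde x(t)|\le2\lambda^{\delta-1}$. They are \emph{close} if, for every integer $i\in[0,t_j]$, their ancestors of level $l$ are within $\eta_3$ at time $i$, where $t_l\le i<t_{l+1}$. Here a node counts as its own ancestor. Otherwise they are \emph{far}.

\emph{Close pairs.} Fix a node $P$ of level $j$ and $\varrho\ge1/\lambda$. We claim that at most $\lambda^{C\delta}(\lambda\varrho)^k$ nodes are close to $P$ and within $\varrho$ of it at time $t_j$.

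To each node associate the curve that starts at its root and follows its ancestor of level $l$ on $(t_{l-1},t_l]$. Its jumps have size at most $\lambda^{\varepsilon-1}$. For nodes close to $P$, these curves are within $2\eta_3$ of the curve of $P$ at integer times. So the difference of any two of them satisfies the hypothesis of Lemma \ref{lem:hyp} along the curve of $P$, with $\beta=O(\lambda^{\varepsilon-1})$. It has $\Delta_0^s=0$, since all roots have the same $x'$.

By \eqref{eq:hyp}, with $\Delta^c$ taken at the final time, at most $\lambda^{C\delta}(\lambda\varrho)^{k-1}$ roots occur. Sort the nodes by their root and by their final unstable component, rounded to a multiple of $1/\lambda$. This gives at most $\lambda^{C\delta}(\lambda\varrho)^k$ classes. By \eqref{eq:hyp}, with $\Delta^c$ taken at the initial time, two curves in one class stay within $\lambda^{2\varepsilon-1}$. By \eqref{eq:children} this leaves $O(\lambda^{2\varepsilon})$ choices of child at each level. So each class has $O(\lambda^{2\delta})$ members, and the claim follows.

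Call two leaves \emph{adjacent} if they are close and within $\lambda^{\gamma-1}$ at time $t_j$. A leaf is adjacent to at most $\lambda^{k\gamma+C\delta}$ leaves. To treat the other close pairs, condition on the bumps before $t_j$ and apply Proposition \ref{prp:pairs}(ii). As $n-1>k$, the expected number of such pairs of leaves that meet is at most
\begin{equation}\label{eq:close}
\lambda^{n-\gamma+C\delta}\sum_{\text{dyadic }\varrho\ge\lambda^{\gamma-1}}(\lambda\varrho)^{k-(n-1)}\le\lambda^{n-2\gamma+C\delta}.
\end{equation}

\emph{Far pairs.} Fix one of the $O(\log\lambda)$ integers $i\in[0,t_j]$, and let $t_l\le i<t_{l+1}$. Consider only pairs whose ancestors of level $l$ are more than $\eta_3$ apart at time $i$. We claim that
\begin{equation}\label{eq:far}
\E\sum_{P,\tilde P\text{ meet}}\pi_P\pi_{\tilde P}\le\lambda^{2(k-1)-n+C\delta}.
\end{equation}
The set of $(\zeta,\tilde\zeta)$ with $|x-\tilde x|\le\lambda^{2\delta-1}$ has measure at most $\lambda^{C\delta-n}$. If $l=j$, then \eqref{eq:far} follows from this and Proposition \ref{prp:pairs}(i).

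Suppose that $l<j$. For $l<j'\le j$, let $\mathfrak M_{j'}$ be the expected distribution at time $t_{j'}$ of the pairs of level $j'$, weighted by $\pi_P\pi_{\tilde P}$. It is enough to show that
\begin{equation}\label{eq:flat}
\mathfrak M_{j'}(B\times\tilde B)\le\lambda^{2(k-1)+C\delta+Cj'\varepsilon}\,|B|\,|\tilde B|
\end{equation}
for all balls $B,\tilde B$ of radius $1/\lambda$. Indeed $j\varepsilon\le\delta$, and the flow from $t_j$ to $t$ is uniformly bi-Lipschitz and independent of the earlier bumps.

For $j'=l+1$, \eqref{eq:flat} follows from Proposition \ref{prp:pairs}(i), because the flow from $i+1$ to $t_{l+1}$ is $\lambda^{C\delta}$-bi-Lipschitz and children are within $\lambda^{C\delta-1}$ of their parents. To pass from $j'$ to $j'+1$, fix the bumps in $[t_{j'},t_{j'+1}]$, which are independent of the earlier ones, and let $\Phi$ be the flow over this interval. A parent has $O(1)$ children in $B$, by \eqref{eq:children}. If it has any, then it lies within $\lambda^{\varepsilon-1}$ of $\Phi^{-1}(B)$. This neighbourhood has diameter at most $\lambda^{C\delta-1}$. On it, $\Phi$ is affine up to $O(\lambda^{C\delta-2})$, and $J$ is constant up to a factor $2$ by H\"older continuity of the unstable line. By Lemma \ref{lem:linear}(iii), it is covered by $J\lambda^{C\varepsilon}$ balls of radius $1/\lambda$. The factor $J$ cancels the factor $1/J$ in the weight of a child. The same applies to $\tilde B$, and this proves \eqref{eq:flat}.

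Dividing \eqref{eq:far} by the square of the least weight of a leaf, we see that far pairs of leaves also obey the bound \eqref{eq:close}. Finally, at a point where $\fm>\lambda^{(k+1)\gamma}$, at least half of the $\fm^2$ pairs of tubes come from nonadjacent leaves. Each tube has cross-section $O(\lambda^{n\delta-n})$. So the expectation of the integral is at most $\lambda^{C\delta-2\gamma}$.
\end{proof}

\section{Branching Gaussian beams}\label{s:beams}

Fix $\omega$ as in Proposition \ref{prp:overlap}, and let $\opL$ now denote the perturbed sub-Laplacian. We conjugate it by the square root of the density of the measure, so that it is symmetric for $dt\,dx$. This factor and its inverse are tame, and do not affect our estimates. For a tame orthonormal frame, $\opL$ is then the sum of the squares of the Weyl quantizations of the $h_j$, plus a tame real function. We shall solve, approximately, equations for
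\[
\mathcal A_E=\lambda^{-1}\opL-\lambda E,\qquad E\in[E_0,2E_0],\quad E_0=1/\eta_2 .
\]
An error is \emph{negligible} if it can be made smaller than any prescribed power of $1/\lambda$ by taking finitely many terms in our expansions. We write $\equiv$ for equality up to such errors.

Let $P=(x(t),\xi(t))$ be a node. Rotating an orthonormal frame by a tame matrix that depends only on $t$, we obtain a frame $X_0,\dots,X_{r-1}$ such that $X_0$ is tangent to the projection of $P$. Let $a_j=X_jt$, with $a_0>0$ near this curve. Then
\[
h_0=a_0(\xi_0+\fp),\qquad h_j=a_j(\xi_0+\fp)+\tilde h_j\quad(j\ge1),
\]
where $\fp$ and $\tilde h_j$ are functions of $(t,x,\xi)$, linear in $\xi$. The slice $\cP_t$ is defined by $\tilde h_1=\dots=\tilde h_{r-1}=0$, and $P$ is a trajectory of the Hamiltonian $\fp$.

We also use the characteristics $(x(t),z\xi(t))$ for $z\in[1,2]$. Along such a curve, let $\sh_j$ be the linear Taylor term of $\tilde h_j$, and $\fp_2$ the quadratic Taylor term of $\fp$. We regard polynomials on $\R^{2n}$ as operators in a variable $y\in\R^n$, by Weyl quantization. There is a symplectic splitting
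\[
\R^{2n}=\cF_t\oplus T\cP_t,
\]
where $T\cP_t$ is the common kernel of the $\sh_j$ and $\cF_t$ is spanned by their Hamiltonian vectors. We call the summands \emph{fast} and \emph{slow}, respectively. The form $\sum\sh_j^2$ is positive definite on $\cF_t$. Its quantization has lowest eigenvalue $z\mu(t)$, and both $\mu$ and the spectral gap lie between $\eta^C$ and $\eta^{-C}$. The vectors and linear maps of Lemma \ref{lem:linear} are transferred to general $z$ by multiplying momenta by $z$. This preserves their properties, and we omit it from the notation.

Define
\[
W_Pv(t,x)=\exp\bigl(\ii\lambda^2z\,\xi(t)\cdot(x-x(t))+\ii\lambda\Theta_P(t)\bigr)\,v\bigl(t,\lambda(x-x(t))\bigr),
\]
with a smooth cutoff to $|x-x(t)|\le\lambda^{-1/2}$ understood. Here
\[
\Theta_P'=a_0^{-1}\sqrt{E-z\mu},
\]
and from now on the $a_j$ are evaluated on the curve, where $\eta^C\le a_0\le\eta^{-C}$. For a root we set $\Theta_P(0)=0$. For a child $P_i$ of a node $P$ of level $j$ we require that
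\begin{equation}\label{eq:constant}
\Theta_{P_i}=\Theta_P+\lambda z\,\xi_P\cdot(x_{P_i}-x_P)\qquad\text{at time }t_{j+1}.
\end{equation}
Thus, up to a term linear in $z$ and independent of $t$ and $E$,
\begin{equation}\label{eq:phase}
\Theta_P(t)=\int_0^ta_0^{-1}\sqrt{E-z\mu}\,dt',
\end{equation}
where the integral follows the successive ancestors of $P$.

Let $\Lambda=\lambda^{C_1\delta}$, where $C_1$ is a sufficiently large constant. An amplitude $v(t,y;z,E)$ is \emph{bounded} if, for every $m$, each Schwartz seminorm in $y$ of its derivatives of order $m$ in $(t,z,E)$ is $\lessapprox\Lambda^m$.

\begin{prp}\label{prp:beam}
Let $P$ be a node of level $j$, with $1\le j<j_*$, and let $g$ be a bounded amplitude supported in $t_j+1\le t\le t_j+2$. Then there are an amplitude $v$ supported in $t_j+1\le t\le t_{j+1}+2$, and uniformly bounded amplitudes $g_i$ supported in $t_{j+1}+1\le t\le t_{j+1}+2$, such that
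\begin{equation}\label{eq:beam}
\mathcal A_EW_Pv\equiv W_Pg-J_P^{-1/2}\sum_iW_{P_i}g_i,
\end{equation}
and $|\partial_E^mv|\lessapprox\Lambda^{C(m+1)}$ for all $m$.

If $P$ is a root, the same holds for some bounded $g$ supported in $-2\le t\le-1$. In this case $v$ is supported in $-2\le t\le t_1+2$, is bounded for $|t|\le1$, and satisfies $v(0,0)=1+o(1)$.
\end{prp}

\begin{proof}
We write $T(\bw)$ for the phase space translation by $\bw\in\R^{2n}$, and $\Mp(S)$ for the metaplectic operator of a symplectic map $S$ (see \cite{Fo}). Their bounds on the Schwartz space are polynomial in $|\bw|$ and $\|S\|$. So they preserve bounded amplitudes when $\bw$ and $S$ are tame functions of $(t,z,E)$.

\emph{Step 1: expansion.} Let $D_t=-\ii\partial_t$, and similarly for $x$ and $y$. Conjugation by $W_P$ replaces $x$ by $x(t)+y/\lambda$, and replaces $\lambda^{-1}D_x$ and $\lambda^{-1}D_t$ by
\[
\lambda z\xi+D_y\qquad\text{and}\qquad-\lambda z\,\xi\cdot\dot x+z\dot\xi\cdot y-\dot x\cdot D_y+\Theta'+\lambda^{-1}D_t .
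\]
By Hamilton's equations for $\fp$, the quantizations of $\lambda^{-1}h_0$ and $\lambda^{-1}h_l$, $l\ge1$, become
\begin{gather*}
a_0\Theta'+\lambda^{-1}\bigl(a_0(D_t+\fp_2)+\mathcal Q_1\bigr)+\cdots,\\
\sh_l+a_l\Theta'+\lambda^{-1}(a_lD_t+\mathcal Q_2)+\cdots .
\end{gather*}
Here $\mathcal Q_m$ stands for a polynomial of degree at most $m$ in $(y,D_y)$ with tame coefficients. Hence $\mathcal A_E$ becomes $\sum_{m\ge0}\lambda^{1-m}L_m$, where $L_m$ is a formally symmetric polynomial in $(y,D_y,D_t)$ of degree at most $m+2$, with tame coefficients. By the choice of $\Theta'$,
\begin{align*}
L_0&=\sum_{l\ge1}(\sh_l+a_l\Theta')^2-z\mu,\\
L_1&=\varkappa\,(D_t+\fp_2)+\mathcal Q_1+\sum_{l\ge1}[\sh_l+a_l\Theta',\,a_lD_t+\mathcal Q_2]_+,
\end{align*}
where $\varkappa=2a_0^2\Theta'>0$ and $[\cdot,\cdot]_+$ is the anticommutator.

\emph{Step 2: the transport equation.} Split $y$ into $(r-1)/2$ fast and $(n+k)/2$ slow variables. Define a symplectic map $\hat S(t)$ of $\R^{2n}$ as follows. On the fast factor it is a tame symplectic frame of $\cF_t$; such a frame is obtained by unitary parallel transport for a tame compatible complex structure. On the slow factor it is a tame symplectic frame of $T\cP_{t_j}$, followed by $S(t)$. Then $\|\hat S(t)\|\le\Lambda$, and the quadratic Hamiltonian $\mathfrak s$ that generates $\hat S(t)$ is tame.

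The quadratic form $\fp_2-\mathfrak s$ vanishes on $T\cP_t$. Indeed, the characteristic vector field is the Hamiltonian field of $\fp$ plus a combination of those of the $\tilde h_l$, with coefficients that vanish along $P$. So, at points of $T\cP_t$, the Hamiltonian fields of $\mathfrak s$ and $\fp_2$ differ by an element of $\cF_t$, which is symplectically orthogonal to $T\cP_t$.

Choose the tame vector $\bw_f(t)\in\cF_t$ with $\sh_l(\bw_f)=-a_l\Theta'$, and conjugate by $T(\bw_f)\Mp(\hat S)$. Then each $\sh_l+a_l\Theta'$ becomes a tame linear form in the fast variables. So $L_0$ becomes an oscillator $\mathcal H(t)$ in these variables, whose kernel is spanned by an even normalized Gaussian $\varphi_t$. Both $\varphi_t$ and the inverse of $\mathcal H(t)$ on $\varphi_t^\perp$ satisfy tame estimates in the Schwartz space. Moreover $D_t$ becomes $D_t+(\mathcal Q_1-\mathfrak s)\circ\hat S$.

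Now apply the conjugated $L_1$ to $\varphi_t\otimes f$, where $f$ depends on $t$ and the slow variables, and take the inner product with $\varphi_t$ in the fast variables. Terms that are odd in the fast variables disappear. Hence $\fp_2-\mathfrak s$ contributes only a scalar, and the anticommutators contribute no $D_t$ and only terms of degree at most one in the slow variables. By symmetry, the resulting operator on $f$ has the form
\[
\varkappa^{1/2}\bigl(D_t+\mathfrak l_t\circ\hat S(t)+\mathfrak c(t)\bigr)\varkappa^{1/2},
\]
where $\mathfrak l_t$ is a tame real linear form on $T\cP_t$ and $\mathfrak c$ is a tame real function.

The linear term is removed by a further translation $T(\bw_s(t))$, where $\bw_s(t)\in T\cP_t$ solves the linearized equation forced by the Hamiltonian vector of $\mathfrak l_t$. By Lemma \ref{lem:linear}(ii), $\bw_s$ can be taken tame. The remaining scalar is tame and real, and is removed by a tame phase $\vartheta$. We obtain a unitary operator
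\[
U=e^{\ii\vartheta}\,T(\bw_f+\bw_s)\Mp(\hat S).
\]
If $\tilde L_m=U^{-1}L_mU$, then $\tilde L_0=\mathcal H$, and the compression of $\tilde L_1$ to the ground state is $\varkappa^{1/2}D_t\varkappa^{1/2}$. For $m\ge1$, $\Lambda^{-Cm}\tilde L_m$ preserves bounded amplitudes. So do $U$ and $U^{-1}$ on $|t-t_j|\le2$.

\emph{Step 3: solution.} Given a bounded $\tilde g$ supported in $t\ge t_j+1$, set
\[
v_0=\ii\,\varphi_t\otimes\varkappa^{-1/2}\int_{t_j}^t\varkappa^{-1/2}\langle\tilde g,\varphi\rangle\,dt',\qquad v_1=\lambda^{-1}\mathcal H^{-1}(\tilde g-\tilde L_1v_0).
\]
By Step 2, the argument of $\mathcal H^{-1}$ is orthogonal to $\varphi_t$. The amplitude $v_0+v_1$ is bounded, and $\sum\lambda^{1-m}\tilde L_m(v_0+v_1)-\tilde g$ is $\lambda^{-1}\Lambda^C$ times a bounded amplitude. As $\delta$ is small, $\lambda^{-1}\Lambda^C\le\lambda^{-1/2}$. Starting from $\tilde g=U^{-1}g$ and iterating, we obtain a bounded $\tilde v$ such that $\mathcal A_EW_PU\tilde v\equiv W_Pg$ for $t\le t_{j+1}+2$. The Taylor remainders and the spatial cutoff give negligible errors, because $U\tilde v$ decays rapidly for $|y|\ge\Lambda^2$.

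For a root, start instead from $v_0=\varkappa^{-1/2}\varphi_t\otimes f_0$, where $f_0$ is a tame translate of the standard Gaussian. Since $T\cP_0$ projects onto $\R^n$, we may choose the translation so that the Gaussian $|Uv_0|$ is centred at $y=0$ when $t=0$. Its value there is $\lambda^{o(1)}$, and we normalize $f_0$ so that $Uv_0(0,0)=1$. As $\tilde L_1v_0$ is orthogonal to $\varphi_t$, the same iteration gives a solution of the homogeneous equation on $[-2,t_1+2]$ that differs from $v_0$ by $O(\lambda^{-1/2})$. Cutting it off in $[-2,-1]$ produces $g$, which is bounded for the reason given in the next step.

\emph{Step 4: branching.} Let $\chi_+(t)$ be a cutoff that drops from $1$ to $0$ in the interval $I=[t_{j+1}+1,t_{j+1}+2]$, and set $v=U\chi_+\tilde v$. Then
\[
\mathcal A_EW_Pv\equiv W_Pg-W_PUg',\qquad g'=-\sum_{m\ge1}\lambda^{1-m}[\tilde L_m,\chi_+]\tilde v .
\]
The coefficient of $D_t$ in $\tilde L_1$ is a tame polynomial in the fast variables alone. Therefore $g'$ is bounded, with no loss of a power of $\Lambda$.

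By Lemma \ref{lem:linear}(iii), on $I$ we have $\hat S(t)=\hat S_1(t)\Gamma_J\hat S_2$ with $\hat S_1,\hat S_2$ tame. Here $\Gamma_J$ dilates the first slow variable $y_1$, and $\hat S_1(t)\partial_{y_1}=\be(t)$. Let $g''=\Mp(\hat S_2)g'$. Choose $\theta\in C_c^\infty(\R)$ whose integer translates sum to $1$. Then
\begin{gather*}
\Mp(\Gamma_J)g''=J^{-1/2}g''(y_1/J,y')=J^{-1/2}\sum_{i\in\Z}T(i\partial_{y_1})g''_i,\\
g_i''(y)=\theta(y_1)\,g''((y_1+i)/J,y').
\end{gather*}
The amplitudes $(1+|i|/J)^mg_i''$ are uniformly bounded, for every $m$. So the terms with $|i|>J\lambda^\varepsilon$ are negligible. Moving the translations to the left, we find that
\[
Ug'\equiv J^{-1/2}\sum_{|i|\le J\lambda^\varepsilon}T(i\be(t))\,g_i''' .
\]
The $g_i'''$ are bounded, since commuting two translations produces a real phase whose derivatives are $\lessapprox J\lambda^\varepsilon\le\Lambda$.

By \eqref{eq:children} we may replace $i\be(t)$ by $\bw_i=\lambda(x_{P_i}-x_P,\,z\xi_{P_i}-z\xi_P)$, keeping the amplitudes bounded. Direct substitution shows that $W_PT(\bw_i)$ equals $W_{P_i}$ times the exponential of $\ii$ times
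\[
\lambda(\Theta_P-\Theta_{P_i})+\lambda^2z\,\xi_P\cdot(x_{P_i}-x_P)+\text{(a quadratic form in $\bw_i$)} .
\]
The first two terms cancel at $t=t_{j+1}$, by \eqref{eq:constant}. The $t$-derivative of the first is $O(\lambda^{C\delta})$, since $P_i$ is within $\lambda^{C\delta-1}$ of $P$. So is that of the second, by \eqref{eq:children} and because $(\xi\cdot dx)(\be(t))$ is constant. The same bounds hold for higher derivatives. Hence the exponential can be absorbed into a bounded amplitude $g_i$, and \eqref{eq:beam} follows. The bound for $\partial_E^mv$ follows from $v=U\chi_+\tilde v$ and $\|\hat S\|\le\Lambda$.
\end{proof}

\section{The lower bounds}\label{s:final}

We now assemble the beams and deduce the results stated in the introduction.

\begin{proof}[Proof of Proposition \ref{prp:key}]
We take the perturbed structure fixed in Section \ref{s:beams}. Apply Proposition \ref{prp:beam} to the roots, then to their children, and so on, stopping at the leaves. There are at most $j_*$ generations, so all the amplitudes $g_P$ obtained are uniformly bounded. Fix a nonzero, nonnegative $\chi_1\in C_c^\infty((1,2))$, and set
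\[
u_E=\sum_P\pi_P^{1/2}\int\chi_1(z)\,W_Pv_P\,dz,\qquad
G_E=\sum_{P\text{ leaf}}\pi_P^{1/2}\int\chi_1(z)\,W_Pg_P\,dz,
\]
where the first sum is over the proper ancestors of leaves. The identities \eqref{eq:beam} telescope:
\[
\mathcal A_Eu_E\equiv G_E^--G_E,
\]
where $G_E^-$ comes from the roots and is supported in $-2\le t\le-1$.

\emph{Size of $G_E$.} By \eqref{eq:phase}, $-\partial_z^2\Theta_P\gtrapprox1$ for $t\ge1$. The rest of the phase of $W_P$ is linear in $z$. So van der Corput's lemma bounds each integral in $G_E$ by $\lambda^{C\delta-1/2}$. Each is negligible outside its tube. Up to a negligible error, therefore,
\[
|G_E|\le\lambda^{(\gamma-r-1)/2+C\delta}\,\fm .
\]
From now on $E$ runs over the $\lambda^{1+o(1)}$ points of $\lambda^{-1}\Z\cap[E_0,2E_0]$. Write $G_E=G_E'+G_E''$, where $G_E''$ is the restriction to $\{\fm>\lambda^{(k+1)\gamma}\}$. By Proposition \ref{prp:overlap},
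\begin{equation}\label{eq:G}
\|G'_E\|_\infty\le\lambda^{C\gamma-(r+1)/2},\qquad\sum_E\|G''_E\|_2^2\le\lambda^{-r-\gamma+C\delta}.
\end{equation}

\emph{Size of $u_E$.} Let $\mathcal B$ be the set of points whose displacement from $o$, in the coordinates $(t,x)$, has length at most $\lambda^{-1-\delta}$ and distance at most $\lambda^{-2-\delta}$ from $H_o$. Its measure is comparable to $\lambda^{-Q-d\delta}$. Only roots contribute to $u_E$ on $\mathcal B$. For a root, $\xi(t)\cdot(x-x(t))$ vanishes at $o$, and its differential there belongs to $H_o^\perp$. Hence the whole phase of $W_P$ is $o(1)$ on $\mathcal B$, and $W_Pv_P=1+o(1)$ there. Define
\[
u(\tau)=\sum_E\chi_1(E/E_0)\,e^{-\ii\lambda E\tau}u_E .
\]
Summing over the roots and over $E$, we obtain
\begin{equation}\label{eq:peak}
|u(0)|\gtrapprox\lambda^k\qquad\text{on }\mathcal B .
\end{equation}

\emph{Relation between them.} Define $G(\tau)$ and $G^-(\tau)$ in the same way as $u(\tau)$. Then
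\[
(D_\tau+\lambda^{-1}\opL)u\equiv G^--G .
\]
By \eqref{eq:phase}, $\partial_E\Theta_P$ is $o(1)$ everywhere, is at least $\eta_2$ when $t\ge1$, and is at most $-\eta_2$ when $t\le-1$. Poisson summation turns the sums over $E$ into integrals with phases $\lambda(\Theta_P-E(\tau+2\pi m))$, $m\in\Z$. Each integration by parts away from stationary points gains at least $\lambda^{-1/2}$. It follows that $u(1)$ is negligible, that $G^-$ is negligible on $[0,1]$, and that $G$ is negligible on $[-2,0]\cup[1,2]$.

Take $\chi_0\in C_c^\infty((-2,2))$ equal to $1$ on $[0,1]$. Duhamel's formula gives, with an error negligible in $L^2$,
\begin{equation}\label{eq:duhamel}
u(0)\equiv\ii\int\chi_0(\tau)e^{\ii\tau\opL/\lambda}G(\tau)\,d\tau\equiv\sum_EF_E(\opL)G_E,
\end{equation}
where
\[
F_E(\sigma)=\ii\,\chi_1(E/E_0)\,\psi\Bigl(\frac{\sigma}{\lambda^2E_0}\Bigr)\int\chi_0(\tau)e^{\ii\tau(\sigma/\lambda-\lambda E)}\,d\tau .
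\]
We could insert $\psi$ because the last integral is negligible where $\psi\ne1$. The $F_E$ are rapidly decaying bumps of width $\lambda$, centred at distinct points of $\lambda\Z$. Hence $\sum_E|F_E|^2\le C$ and, for all choices of signs,
\begin{equation}\label{eq:norms}
\Bigl\|\sum_E\pm F_E\Bigr\|_{L^\infty_{\kappa,\sloc}}\lessapprox\lambda^\kappa,\qquad\|F_E\|_{(\kappa)}\lessapprox\lambda^\kappa .
\end{equation}

\emph{Conclusion.} By \eqref{eq:peak}, $\|u(0)\|_{L^2(\mathcal B)}\ge\lambda^{k-Q/2-C\delta}=\lambda^{-r/2-C\delta}$. By \eqref{eq:G} and the spectral theorem, $\|\sum F_E(\opL)G_E''\|_2\le\lambda^{-r/2-\gamma/2+C\delta}$, which is much smaller. So \eqref{eq:duhamel} and H\"older's inequality on $\mathcal B$ give
\begin{equation}\label{eq:lower}
\Bigl\|\sum_EF_E(\opL)G_E'\Bigr\|_p\ge\lambda^{k-Q/p-C\delta}.
\end{equation}
With independent random signs $\epsilon_E$, this sum is the expectation of $(\sum\epsilon_EF_E)(\opL)\sum\epsilon_EG_E'$. By Khintchine's inequality and \eqref{eq:G}, $\E\|\sum\epsilon_EG_E'\|_p\le\lambda^{C\gamma-r/2}$. Hence some choice of signs yields a function $F_\lambda=\sum\pm F_E$ with
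\[
\|F_\lambda(\opL)\|_{L^p\to L^p}\ge\lambda^{k+r/2-Q/p-C\gamma}=\lambda^{Q(1/2-1/p)-C\gamma}.
\]
If instead we apply the triangle inequality to \eqref{eq:lower}, we find a single $F_\lambda^\flat=F_E$ with
\[
\|F_\lambda^\flat(\opL)\|_{L^p\to L^p}\ge\lambda^{Q(1/2-1/p)-1/2-C\gamma}.
\]
Since $\gamma$ is arbitrarily small, these bounds and \eqref{eq:norms} prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:generic} and \ref{thm:open} and of Corollary \ref{cor:BR}]
Let $\mathcal V$ be the open set of Proposition \ref{prp:versal}. If structures converge in $C^\infty$, their sub-Laplacians converge on the common core $C^\infty(M)$, and hence in the strong resolvent sense. So, for each $F\in C_c^\infty((0,\infty))$, the norm $\|F(\opL)\|_{L^p\to L^p}$ is a lower semicontinuous function of the structure.

Fix rational numbers $p>2$ and $0<s<Q(1/2-1/p)$, and $m\in\mathbb N$. The structures for which
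\[
\|F(\opL)\|_{L^p\to L^p}>m\,\|F\|_{L^\infty_{s,\sloc}}\qquad\text{for some }F\in C_c^\infty((0,\infty))
\]
form an open set. This set is dense in $\mathcal V$, by Proposition \ref{prp:key} applied with a slightly larger $s$ and arbitrary $K$. On the intersection of these countably many sets, \eqref{eq:main} holds for rational $p>2$. It extends to all $p$ by interpolation with $L^2$ and duality.

In step two, \eqref{eq:upper} gives equality. A weak type $(1,1)$ estimate of order $s$ implies \eqref{eq:MH} for all $p$, and therefore forces $s\ge Q/2$. Both theorems now follow from the density statements in Proposition \ref{prp:versal}.

Finally, for $F\in C_c^\infty((0,\infty))$ the operator $F(\opL)$ is a constant multiple of
\[
\int_0^\infty F^{(\kappa+1)}(\sigma)\,\sigma^\kappa\,(1-\opL/\sigma)_+^\kappa\,d\sigma .
\]
Uniform $L^p$ boundedness of the means of order $\kappa$ thus implies that $\|F(\opL)\|_{L^p\to L^p}\le C\|F\|_{(\kappa)}$. The same category argument, with $F_\lambda^\flat$ in place of $F_\lambda$, rules this out on a residual subset of $\mathcal V$ for all rational $p>2$ and rational $\kappa$ with $0\le\kappa<Q(1/2-1/p)-1/2$. The remaining cases follow by interpolation, duality and monotonicity in $\kappa$.
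\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMM} J. Ahrens, M. G. Cowling, A. Martini and D. M\"uller, \emph{Quaternionic spherical harmonics and a sharp multiplier theorem on quaternionic spheres}, arXiv:1612.04802.

\bibitem{An} N. Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. \textbf{168} (2008).

\bibitem{Che} P. R. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973).

\bibitem{Chr} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. \textbf{328} (1991).

\bibitem{CL} Y. Colin de Verdi\`ere and C. Letrouit, \emph{Propagation of well-prepared states along Martinet singular geodesics}, arXiv:2105.03305.

\bibitem{Co} J.-M. Coron, \emph{Global asymptotic stabilization for controllable systems without drift}, Math. Control Signals Systems \textbf{5} (1992).

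\bibitem{CKS} M. G. Cowling, O. Klima and A. Sikora, \emph{Spectral multipliers for the Kohn sublaplacian on the sphere in $\mathbb C^n$}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz and A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. \textbf{196} (2002).

\bibitem{ER} S. Eswarathasan and G. Rivi\`ere, \emph{Perturbation of the semiclassical Schr\"odinger equation on negatively curved surfaces}, arXiv:1405.3231.

\bibitem{Fo} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem{Ha} E. Hakavuori, \emph{ODE trajectories as abnormal curves in Carnot groups}, arXiv:2006.09783.

\bibitem{HY} Z. Han and Z. Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. \textbf{65} (1993).

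\bibitem{IV} M. Ingremeau and M. Vogel, \emph{Emergence of Gaussian fields in noisy quantum chaotic dynamics}, arXiv:2306.11617.

\bibitem{JS} D. Jerison and A. S\'anchez-Calle, \emph{Estimates for the heat kernel for a sum of squares of vector fields}, Indiana Univ. Math. J. \textbf{35} (1986).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{MM14} A. Martini and D. M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. Lond. Math. Soc. \textbf{109} (2014).

\bibitem{MM16} A. Martini and D. M\"uller, \emph{Spectral multipliers on $2$-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. \textbf{25} (2023).

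\bibitem{MaMe} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoam. \textbf{6} (1990).

\bibitem{Me} R. Melrose, \emph{Propagation for the wave group of a positive subelliptic second-order differential operator}, in: Hyperbolic equations and related topics, Academic Press, 1986.

\bibitem{MS} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. \textbf{73} (1994).

\bibitem{Ra} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in: Studies in partial differential equations, Math. Assoc. America, 1982.

\bibitem{Sa} N. Savale, \emph{Spectrum and abnormals in sub-Riemannian geometry: the 4D quasi-contact case}, arXiv:1909.00409.

\bibitem{SS} A. Seeger and C. D. Sogge, \emph{On the boundedness of functions of (pseudo-) differential operators on compact manifolds}, Duke Math. J. \textbf{59} (1989).

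\bibitem{Y} Z. Yang, \emph{Sharp spectral multiplier thresholds on two-step stratified Lie groups}, arXiv:2612.37612.

\end{thebibliography}

\end{document}
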